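\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\les}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}[thm]
\numberwithin{equation}{section}

\title[Skew mean curvature flow]{Unconditional global well-posedness of skew mean curvature flow for small critical data in $d\geq 3$ dimensions}
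\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The skew mean curvature flow is a quasilinear Schr\"odinger evolution for $d$ dimensional submanifolds of $\R^{d+2}$. For every $d\ge3$ we prove that it is globally well-posed for perturbations of a plane whose curvature is small in the scale invariant space $\dot H^{d/2-1}$. The uniqueness is unconditional: it holds among weak solutions with this Sobolev regularity, with no gauge condition and no dispersive bound assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Under the skew mean curvature flow (SMCF), a submanifold of codimension two moves with normal velocity equal to its mean curvature vector turned by a right angle. This article concerns perturbations of a plane of dimension $d\ge3$ which are small at the scaling regularity. We show that they generate global solutions, and that these are the only weak solutions with that regularity.

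\subsection{The (SMCF) equations}
Consider a family of immersions $F(t):\R^d\to\R^{d+2}$, with induced metric $g$ and mean curvature vector $\bH=\Delta_gF$. If $J$ is the positive rotation by $\pi/2$ in the normal planes, then the flow is
\begin{equation}\label{smcf}
(\p_tF)^\perp=J\bH,\qquad F(0)=F_0 .
\end{equation}
The tangential velocity is free, so uniqueness can only hold up to reparametrization.

For $d=1$ this is the vortex filament equation, and in higher dimensions it describes vortex membranes \cite{Kh}. Smooth solutions for compact submanifolds were constructed by Song--Sun \cite{SS} and by Song \cite{So}, who also proved their uniqueness. Li \cite{Li} studied regular perturbations of planes.

\subsection{Scaling and function spaces}
The symmetry $F\mapsto\lambda^{-1}F(\lambda^2t,\lambda x)$ preserves the $\dot H^{s_c}$ norm of $\p^2F$, where $\p=\p_x$ and
\[
s_c=\frac d2-1 .
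\]
At this regularity the curvature may be unbounded, the tangent plane may be discontinuous, and the submanifold need not be a graph.

\begin{defn}
A map $F_0:\R^d\to\R^{d+2}$ is \emph{$\ep$-flat} if $\p^2F_0\in H^{s_c}$ and
\[
\|g_0-I_d\|_{L^\infty}+\|\p^2F_0\|_{\dot H^{s_c}}\le\ep .
\]
A \emph{reparametrization} of $F_0$ is a map $F_0\circ\Phi$, with $\Phi$ an orientation preserving bi-Lipschitz homeomorphism of $\R^d$. A \emph{weak solution} on a time interval is a continuous map $F$ which satisfies \eqref{smcf} almost everywhere and, on compact subintervals, obeys
\[
C^{-1}I_d\le g\le CI_d,\qquad \p^2F\in L^\infty H^{s_c},\qquad \p_tF\in L^\infty L^2 .
\]
It is $\ep$-flat if every $F(t)$ is.
\end{defn}

The $L^2$ norm of $\p^2F_0$ is finite but may be arbitrarily large.

\subsection{The main result}

\begin{thm}[Unconditional global well-posedness]\label{main}
Let $d\ge3$ and $s\ge\frac d2-1$. There are constants $0<\ep_0<\ep_1$ such that the following holds for every $\ep$-flat map $F_0$ with $0<\ep\le\ep_0$ and $\p^2F_0\in H^s$.

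a) There is a $C\ep$-flat weak solution $F$ of \eqref{smcf} on $\R$, with $\p^2F\in C(\R;H^s)$ and $g\in C(\R;L^\infty)$.

b) Let $F'$ be any weak solution on an interval $I\ni0$ with $F'(0)=F_0$. Assume either that $F'$ is $\ep_1$-flat, or that
\begin{equation}\label{cont}
\p^2F'\in C(I;H^{s_c}),\qquad g'\in C(I;L^\infty).
\end{equation}
Then $F'(t)$ is a reparametrization of $F(t)$ for every $t\in I$.
\end{thm}

Continuous dependence, a weak Lipschitz bound and global space-time estimates are stated in Theorem~\ref{gauge-thm}, once coordinates have been fixed.

\begin{rem}
There is no smallness in \eqref{cont}. By interpolation, \eqref{cont} holds for every weak solution with $\p^2F'\in L^\infty H^\si$ for some $\si>s_c$.
\end{rem}

Huang and Tataru \cite{HT1} proved local well-posedness for $d\ge4$ and $s>d/2$, assuming that $\p g_0$ is small in $H^{s+1}$ and $\bH_0$ is small in $H^s$. Such data satisfy our hypotheses, by elliptic regularity for $\Delta_gF=\bH$. Their uniqueness class involves local energy norms. They later treated all $d\ge2$ \cite{HT2} and large data \cite{HT3}. The last paper proves uniqueness among solutions with a uniformly $C^2$ parametrization, which gives unconditional uniqueness for $s>d/2$. To our knowledge this was the best such result. For small data, Theorem~\ref{main} lowers the exponent by a full derivative and includes the endpoint.

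Global solutions for small, more regular data were obtained in \cite{Li,HLT}. The closest results on existence are those of Lai--Shao--Zhang--Zhou \cite{LSZZ} for $d\ge5$ and of Shao--Zhang--Zhou \cite{SZZ1} for $d\ge3$. They prove global well-posedness of a gauge fixed system for small curvature in $\dot B^{s_c}_{2,1}$, a proper subspace of $\dot H^{s_c}$. Their difference estimates rest on bilinear space-time bounds, which are propagated by a bootstrap argument. The main point here is that \emph{every} small weak solution satisfies such bounds in suitable coordinates. This does not follow from continuity in time of the relevant norms, since these are not known to be finite on any interval.

\begin{rem}
For $d=2$, Shao--Zhang--Zhou \cite{SZZ2} construct arbitrarily small data, with curvature in $H^\si$ and $0<\si<(\sqrt{89}-7)/10$, for which smooth approximations converge to geometrically distinct solutions. In view of their result, the restriction $d\ge3$ cannot be dropped. We do not treat large data, and we make no claim for $s<s_c$.
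\end{rem}

The notion of unconditional well-posedness is due to Kato \cite{Ka}. For semilinear results at the scaling regularity see \cite{MP} for wave maps and \cite{CSZ,LZ} for the cubic Schr\"odinger equation.

\subsection{An overview of the paper}
The proof has three ingredients.

(i) \emph{The gauge.} In place of the harmonic or heat coordinates of \cite{HT1,HT2}, we require each dyadic piece of $F$ to be normal, in the paraproduct sense, to the lower frequency part of the submanifold. This condition is local in space at each frequency, so no singular integrals appear in the equations. It is defined in Section~\ref{s:gauge}. Its consequences are derived in Section~\ref{s:ell}, after the notation of Section~\ref{s:not}.

(ii) \emph{A cubic equation for $F$ itself.} In Section~\ref{s:para} we show that the normal component of each dyadic piece solves a Schr\"odinger equation whose source has a pointwise cubic bound. This component is a good unknown in the sense of Alinhac \cite{Al}. The frame which defines it is built scale by scale, as in Tao's work on wave maps \cite{Tao}, which is also the source of frequency envelopes. The cubic terms are handled by the bilinear estimates of Section~\ref{s:bil}. For these we follow the interaction Morawetz method \cite{CKSTT,PV}, in the variable coefficient form of Ifrim--Tataru \cite{IT}.

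(iii) \emph{Induction on the time scale.} In Section~\ref{s:wp} we measure frequency $2^k$ on time intervals of length $L4^{-k}$, for all $k$ at once. The bounds are elementary for $L=1$, and we show that $L$ can be doubled indefinitely. Frequency dependent time intervals are familiar from \cite{BGT,KT}. Here the loss caused by subdivision is removed entirely, because high frequencies act weakly on low ones in the undifferentiated equation.

In Section~\ref{s:flow} we put an arbitrary small weak solution in the gauge, and we prove Theorem~\ref{main}.

\section{The equations and the gauge choice}\label{s:gauge}

We fix an integer $r\ge\max(s,2d+6)$. Implicit constants and smallness thresholds may depend on $d$ and $r$.

\subsection{The conservative form}
Let $E=\p F$, a $(d+2)\times d$ matrix. Then $g=E^TE$, and $\Pi=1-Eg^{-1}E^T$ is the normal projection. The dot product is extended bilinearly to complex vectors. Since $\det(E,v,w)=\sqrt{\det g}\;w\cdot J\Pi v$, the flow is equivalent to
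\begin{equation}\label{cons}
\det(E,\p_tF,w)+\p_\al\big(\mathfrak g^{\al\be}(E)\,(E^Tw)_\be\big)=0\quad\text{for all } w\in\mathbb C^{d+2},
\end{equation}
where $\mathfrak g(E)=\sqrt{\det g}\,g^{-1}$. Functions of $E$ will only be evaluated where $|E^TE-I_d|\le\frac12$. We extend them smoothly, with compact support, to all matrices.

\subsection{Paradifferential coordinates}
Let $P_{\le k}$ have symbol $\varphi(2^{-k}\xi)$, where $\varphi$ is smooth and radial, equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. For $k\in\Z$ put
\[
P_k=P_{\le k}-P_{\le k-1},\quad \tilde P_k=P_{\le k+1}-P_{\le k-2},\quad F_k=P_kF,\quad E_k=P_kE,\quad E_{\le k}=P_{\le k}E .
\]

Let $F$ be $\ep$-flat. Since $\p E\in L^2$ and $d\ge3$, there is a constant matrix $E_\infty$ with $E-E_\infty\in L^{2d/(d-2)}$. It is independent of time for a weak solution. Bernstein's inequality and the bound $\|E\|_{BMO}\les\ep$ give
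\begin{equation}\label{low}
|E_{\le k}-E_\infty|\les2^{ks_c}\|\p E\|_{L^2},\qquad |E_{\le k}^TE_{\le k}-I_d|\les\ep .
\end{equation}

\begin{defn}
The map $F$ is in the \emph{good gauge} if $E_\infty^TE_\infty=I_d$ and
\begin{equation}\label{gauge}
\GG(F):=\sum_lE_{\le l-3}^TF_l=0 .
\end{equation}
This means that $\sum_{|l-k|\le3}P_k(E_{\le l-3}^TF_l)=0$ for every $k$.
\end{defn}

Differentiate \eqref{gauge} and insert the result in the paraproduct decomposition of $E^TE$. This gives
\begin{equation}\label{g-form}
g-I_d=\sum_{|l-l'|\le2}E_l^TE_{l'}-2\sum_l\p E_{\le l-3}^TF_l .
\end{equation}
The right side is a bounded quadratic map from $\p E\in\dot H^{s_c}$ to $L^\infty$. By Bernstein's inequality,
\begin{equation}\label{g-est}
\|g-I_d\|_{L^\infty}\les\|\p E\|_{\dot H^{s_c}}^2,\qquad \|\p g\|_{\dot H^\si}\les\|\p E\|_{\dot H^{s_c}}\|\p E\|_{\dot H^\si},\quad 0\le\si\le r.
\end{equation}

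The following proposition is proved in Section~\ref{s:flow}.

\begin{prop}[Existence of the gauge]\label{gauge-prop}
Let $\ep_1$ be small, and let $F$ be an $\ep_1$-flat weak solution on $I\ni0$. Then there is a weak solution $\tilde F$ in the good gauge such that each $\tilde F(t)$ is a reparametrization of $F(t)$. Moreover:

a) If $F(t)$ is $\ep$-flat, then $\tilde F(t)$ is $C\ep$-flat.

b) For $s_c\le\si\le r$, the norm $\|\p^2\tilde F(t)\|_{H^\si}$ is bounded in terms of $\|\p^2F(t)\|_{H^\si}$.

c) For two such solutions with $F(0)=F'(0)$, one can arrange that $\tilde F(0)=\tilde F'(0)$.
\end{prop}

We can now give the gauge formulation of the main result. It applies to all small weak solutions, whether or not they are limits of smooth ones.

\begin{thm}[Weak solutions in the good gauge]\label{gauge-thm}
Let $d\ge3$ and let $\ep$ be small. Let $F,F',F^n$ be $\ep$-flat weak solutions in the good gauge on an interval $I_0\ni0$. The following hold uniformly in $I_0$.

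a) For $s_c\le\si\le r$,
\[
\sum_k4^{k\si}\Big(\|\p^2F_k\|_{L^\infty L^2}^2+2^{-ks_c}\|\p^2F_k\|_{L^4L^4}^2\Big)\les\|\p^2F(0)\|_{\dot H^\si}^2 .
\]

b) If $F(0)-F'(0)\in L^2$, then
\[
\|F-F'\|_{L^\infty\dot B^{(d-1)/2}_{2,\infty}}\les\|F(0)-F'(0)\|_{\dot B^{(d-1)/2}_{2,\infty}} .
\]

c) If $\p^2F(0)\in H^s$ and $F^n(0)-F(0)\to0$ in $H^{s+2}$, then $F^n-F\to0$ in $L^\infty\dot H^{s+2}$.
\end{thm}

\section{Function spaces and notation}\label{s:not}

We use the following standard facts, see \cite[Chapter 2]{BCD}. The bounded functions $q$ with $\p q\in\dot H^{s_c}$ form an algebra, which is stable under smooth functions. Multiplication by $q$ is bounded on $\dot B^\si_{2,\rho}$ for $|\si|<d/2$, with norm $\les\|q\|_{L^\infty}+\|\p q\|_{\dot H^{s_c}}$. Also
\begin{equation}\label{prod}
\dot B^{\si_1}_{2,\rho}\cdot\dot H^{\si_2}\subset\dot B^{\si_1+\si_2-d/2}_{2,\rho},\qquad \si_1,\si_2<\tfrac d2,\quad\si_1+\si_2>0 .
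\end{equation}

\subsection{Majorants}
Let $\phi_k(x)=2^{kd}\langle2^kx\rangle^{-d-1}$, so that $\phi_k*\phi_k\les\phi_k$. If $u$ has spectrum in $|\xi|\les2^k$, we write $u^*=\phi_k*|u|$. Then
\begin{equation}\label{slow}
|\p^au|\les2^{k|a|}u^*,\qquad u^*(x)\les\langle2^k(x-y)\rangle^{d+1}u^*(y).
\end{equation}
To a solution we associate the majorants
\[
U_k=4^kF_k^*,\qquad W_k=U_k+(\p_tF_k)^* .
\]
For a sequence $f=(f_k)$ of nonnegative functions, put $f_{\le k}=\sum_{i\le k}f_i$ and $\tilde f_k=\sum_{|l-k|\le3}f_l$. Let $N=r+d+2$ and $\ga_l=\min(2^{-l},2^{Nl})$, and define
\begin{align*}
(\MM f)_k&=\sum_l\ga_{l-k}\,(\phi_k*f_l^2)^{1/2},\\
\CC_k(f,f',f'')&=\phi_k*\sum_{i\le j\le l}2^{(k-j)_+-(i-k)_+}\,\ga_{l-k}\,f_i\,f'_j\,f''_l .
\end{align*}
Shifting an index by $O(1)$ changes these coefficients by a bounded factor. On a given compact time interval $I$ we set
\[
[f,h]=\sup_{z\in\R^d}\|f(t,x)h(t,x+z)\|_{L^2(I\times\R^d)} .
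\]

\begin{lemma}\label{transfer}
Let $\|\cdot\|$ be either the $L^\infty L^2$ norm or $[\,\cdot\,,h]$ for a fixed $h$. Suppose that $2^{1-N}\le w_{k+1}/w_k\le2^{3/4}$.

a) If $\|f_k\|\le w_k$ for all $k$, then $\|(\MM f)_k\|\les w_k$.

b) Suppose that $f\les f^0+\ep\MM f$ pointwise, with $\ep$ small, that $\|f^0_k\|\le w_k$, and that $\sup_k2^{ks_c}\|f_k\|_{L^\infty L^2}<\infty$. Then $\|f_k\|\les w_k$. If $\MM f$ is replaced by $\tilde f$, then $2^{3/4}$ may be replaced by $2^N$.
\end{lemma}

\begin{proof}
Part a) follows from $\|(\phi_k*f_l^2)^{1/2}\|\les\|f_l\|$. The operator $\MM$ is monotone and sublinear, so in b) we may iterate:
\[
f\le C\sum_{n<n_0}(C\ep\MM)^nf^0+(C\ep\MM)^{n_0}f .
\]
By a), with the norm $L^\infty L^2$ and the weight $2^{-ks_c}$, the last term tends to zero as $n_0\to\infty$. Applying a) to the series gives b). The proof for $\tilde f$ is the same.
\end{proof}

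A \emph{frequency envelope} is a sequence with $2^{-r}a_k\le a_{k+1}\le2^{1/8}a_k$. The smallest one above a bounded nonnegative sequence $(\si_k)$ is
\begin{equation}\label{env}
a_k=\sup_j\min\big(2^{(k-j)/8},2^{r(j-k)}\big)\si_j .
\end{equation}

\subsection{The size of a dyadic wave}
A \emph{wave at frequency $2^k$} is a function $u$, Lipschitz in time with values in $L^2$ and with spectrum in $2^{k-2}\le|\xi|\le2^{k+2}$, together with a real symmetric matrix $G(t,x)$ such that
\begin{equation}\label{G-hyp}
\|G-I_d\|_{L^\infty}+\|\p G\|_{L^\infty\dot H^{s_c}}+2^{-k}\|\p G\|_{L^\infty}+4^{-k}\|\p_tG\|_{L^\infty}\ll1 .
\end{equation}
For such a pair we define
\begin{gather*}
\LL=i\p_t+G^{\al\be}\p_\al\p_\be,\qquad \NN(u)=|\LL u|+(2^k|\p G|+|\p_tG|)u^*,\\
\|u\|_{S_k(I)}^2=\|u\|_{L^\infty L^2}^2+\int_I\!\int\NN(u)\,u^*\,dx\,dt .
\end{gather*}
This is not a norm, but its square is monotone and subadditive in $I$. The energy identity and the Cauchy--Schwarz inequality give, for any $t_0\in I$,
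\begin{align}
\|u\|_{S_k}^2&\les\|u(t_0)\|_{L^2}^2+\int_I\!\int\NN(u)u^*\,dx\,dt\label{energy}\\
&\les\|u(t_0)\|_{L^2}^2+4^k\|u\|_{L^2L^2}^2+4^{-k}\|\p_tu\|_{L^2L^2}^2 .\label{crude}
\end{align}

\section{Elliptic estimates}\label{s:ell}

In Sections \ref{s:ell}--\ref{s:wp}, $F$ and $F'$ are $\ep$-flat weak solutions in the good gauge on a compact interval $I_0\ni0$.

When we compare them, $\de$ denotes the difference of corresponding quantities, and $U,W$ denote the sums of the majorants of $F$ and $F'$. We assume that $\de F(0)\in L^2$. Then $\de F\in L^\infty H^{s_c+2}$ and $\de E_\infty=0$. The majorants of $\de F$ are called $U^\de,W^\de$. Given a number $D\ge\|\de F\|_{L^\infty\dot B^{(d-1)/2}_{2,\infty}}$, we set
\[
e_k=2^{3k/2}D,\qquad Y_k=W_k^\de+e_kW_k .
\]

\subsection{The time derivative}
The linearization of the gauge condition is
\[
\GG'(F)v=\sum_l\big(E_{\le l-3}^Tv_l+\p v_{\le l-3}^TF_l\big).
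\]

\begin{lemma}\label{lin}
For any $\ep$-flat map $F$ and $|\si|<d/2$, the operator $\GG'(F)-E^T$ has norm $O_\si(\ep)$ on $\dot B^\si_{2,\rho}$. If $\ep$ is small and $v\in L^2$, then
\[
\|v\|_{\dot B^\si_{2,\rho}}\les\|\Pi v\|_{\dot B^\si_{2,\rho}}+\|\GG'(F)v\|_{\dot B^\si_{2,\rho}} .
\]
\end{lemma}

\begin{proof}
We have $\GG'(F)v-E^Tv=\sum_l(\p v_{\le l-3}^TF_l-E_l^Tv_{\le l+2})$. The first claim therefore follows from $\|E_l\|_{L^2}\les\ep2^{-ld/2}$ and Bernstein's inequality. For the second, write
\[
v=\Pi v+Eg^{-1}\GG'(F)v-Eg^{-1}(\GG'(F)-E^T)v .
\]
The Neumann series for this equation converges both in $L^2$ and in $\dot B^\si_{2,\rho}$.
\end{proof}

For a solution, $\Pi\p_tF=J\bH$ and $\GG'(F)\p_tF=0$. Hence
\begin{equation}\label{Ft}
\|\p_tF\|_{\dot H^\si}\les\|\p^2F\|_{\dot H^\si}\ \ (0\le\si\le s_c),\qquad 2^{ks_c}\|W_k\|_{L^\infty L^2}+2^{-k}\|W_k\|_{L^\infty}\les\ep .
\end{equation}
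The difference $v=\p_t\de F$ satisfies
\[
\Pi v=\de(J\bH)-\de\Pi\,\p_tF',\qquad \GG'(F)v=-\sum_l\big(\de E_{\le l-3}^T\,\p_tF'_l+(\p_tE'_{\le l-3})^T\de F_l\big).
\]
By \eqref{prod} and \eqref{Ft}, both right sides are $O(D)$ in $\dot B^{(d-5)/2}_{2,\infty}$. Thus
\begin{equation}\label{dFt}
2^{ks_c}\|Y_k\|_{L^\infty L^2}+2^{-k}\|Y_k\|_{L^\infty}+\|\de E_{\le k}\|_{L^\infty}\les e_k .
\end{equation}

\subsection{Tangential components and the metric}
At frequency $2^k$ we use the matrix $G=(E_{\le k}^TE_{\le k})^{-1}$. It satisfies \eqref{G-hyp}, by \eqref{low} and \eqref{Ft}. Let
\[
X_k=\sum_{j\le k}2^{-j}W_{\le j}\tilde W_j,\qquad\text{so that}\qquad W_{\le k}^2\les2^kX_k\les\ep^24^k .
\]

\begin{lemma}\label{tang}
For $|a|\le2$ and $b\le1$ we have
\begin{gather}
|E_{\le k}^T\,\p^a\p_t^bF_k|\les2^{k(|a|+2b-3)}W_{\le k}\tilde W_k,\label{tan}\\
2^k|\p G|+|\p_tG|\les2^kX_k,\label{dG}\\
|\de G|\les\sum_{j\le k}4^{-j}\big(U^\de_{\le j}\tilde U_j+U_{\le j}\tilde U^\de_j\big).\label{deG}
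\end{gather}
If $b=0$, then $W$ can be replaced by $U$ in \eqref{tan}.
\end{lemma}

\begin{proof}
Let $\kappa_k$ be the kernel of $P_k$. The gauge condition gives
\[
(E_{\le k}^TF_k)(x)=\sum_{|l-k|\le3}\int\kappa_k(x-y)\big(E_{\le k}(x)-E_{\le l-3}(y)\big)^TF_l(y)\,dy .
\]
The matrix in parentheses equals
\[
\sum_{l-3<i\le k}E_i(y)+\int_0^1(x-y)\cdot\p E_{\le k}(y+\theta(x-y))\,d\theta .
\]
By \eqref{slow} this proves \eqref{tan} for $a=b=0$. The other cases follow by differentiating this bilinear identity. The bounds \eqref{dG} and \eqref{deG} follow by inserting the resulting formula for $E_{\le j}^TE_j$ in
\[
G^{-1}-I_d=\sum_{j\le k}\big(E_{\le j}^TE_j+E_j^TE_{\le j}-E_j^TE_j\big).\qedhere
\]
\end{proof}

\subsection{The normal frame}
For $j-1\le\tau\le j$ put $E^\tau=E_{\le j}-(j-\tau)E_j$, and let $\Pi^\tau$ be the corresponding normal projection. Fix a positively oriented orthonormal normal frame $(\nu_1,\nu_2)$ for $E_\infty$. At each $(t,x)$, transport $m^\tau=\nu_1+i\nu_2$ from $\tau=-\infty$ by
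\begin{equation}\label{ode}
\p_\tau m^\tau=(\p_\tau\Pi^\tau\,\Pi^\tau-\Pi^\tau\p_\tau\Pi^\tau)\,m^\tau .
\end{equation}
The matrix here is skew symmetric, and it is integrable near $-\infty$ by \eqref{low}. Hence $(\nu_1,\nu_2)$ remains an oriented orthonormal normal frame for $E^\tau$, and $\p_\tau\nu_1\cdot\nu_2=0$. Subtracting the equations \eqref{ode} for two solutions, and using skew symmetry and \eqref{dFt}, we get
\begin{equation}\label{dm}
|\de m^\tau|\les e_k,\qquad\tau\le k .
\end{equation}

Let $\p_\mu$ be a space or time derivative, and put $A_\mu=\p_\mu\nu_1\cdot\nu_2$. Then
\[
\p_\tau A_\mu=(\p_\mu\Pi^\tau\nu_1)\cdot(\p_\tau\Pi^\tau\nu_2)-(\p_\tau\Pi^\tau\nu_1)\cdot(\p_\mu\Pi^\tau\nu_2).
\]
This is bilinear in $E_j$ and $\p_\mu E^\tau$. We integrate in $\tau$ and write $m=m^k$. At $\tau=k$ we obtain
\begin{equation}\label{frame}
\p_\mu m=-iA_\mu m-E_{\le k}G\,\p_\mu E_{\le k}^Tm,\qquad 2^k|A_\al|+|\p A_\al|+|A_t|\les2^kX_k .
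\end{equation}
In particular $2^k|\p m|+|\p^2m|+|\p_tm|\les\ep4^k$.

\section{Multilinear estimates for the paradifferential equation}\label{s:para}

Our main variables are
\[
u_k=4^k\tilde P_k(m\cdot F_k).
\]
Together with $G$, this is a wave at frequency $2^k$. It satisfies $u_k^*\les U_k$ and $|\p_tu_k|\les4^kW_k$.

\begin{prop}[The cubic equation]\label{cubic}
The following pointwise bounds hold:
\begin{gather}
\NN(u_k)\les\CC_k(W,W,W),\label{N-bd}\\
W_k\les u_k^*+\ep(\MM W)_k .\label{W-bd}
\end{gather}
\end{prop}

\begin{proof}
Write $\CC_k=\CC_k(W,W,W)$. In the first three steps we show that
\begin{equation}\label{key}
4^k|m\cdot\LL F_k|\les\CC_k .
\end{equation}

\emph{Step 1. Expansion at a point.} Fix $(t,x)$, and freeze $E^\flat=E_{\le k}(t,x)$ and $m=m(t,x)$. Consider the function of $y$
\[
Z=E(y)-E^\flat=\sum_jZ_j,\qquad Z_j=\begin{cases}E_j(y)-E_j(x),&j\le k,\\E_j(y),&j>k.\end{cases}
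\]
Since $E^{\flat T}m=0$, equation \eqref{cons} with $w=m$ reads
\begin{equation}\label{frozen}
\det(E^\flat+Z,\p_tF,m)+\p_{y_\al}\big(\mathfrak g^{\al\be}(E^\flat+Z)(Z^Tm)_\be\big)=0 .
\end{equation}
We apply $4^kP_k$ in $y$, evaluate at $y=x$, and expand in powers of $(Z,\p_tF)$. We have $\det(E^\flat,v,m)=i(\det G)^{-1/2}m\cdot v$. So the linear terms give exactly $4^k(\det G)^{-1/2}m\cdot\LL F_k$.

In the remaining terms, we move the derivative $\p_{y_\al}$ to the kernel of $P_k$, where it costs $2^k$. This kernel is a Schwartz function at scale $2^{-k}$, so we may ignore powers of $\langle2^k(x-y)\rangle$. By \eqref{slow}, a majorant $W_j$ with $j\le k+3$ can then be moved from any point of the segment $[x,y]$ to $y$. In this sense
\begin{equation}\label{Zj}
|Z_j|\les2^{-\max(j,k)}W_j(y),\qquad|\p_tF_j|\les W_j(y).
\end{equation}
The partial sums $Z_{\le j}$ are uniformly bounded, and have spectrum in $|\xi|\le2^{j+1}$.

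\emph{Step 2. Terms of order at least three.} Expand the second term of \eqref{frozen} by Taylor's formula, with a remainder $O(|Z|^{N+5})$. By selecting its three largest indices, we write a monomial of degree at least three as a sum over $i\le j\le l$ of terms $Z_iZ_jZ_l$, multiplied by partial sums $Z_{\le i}$ or $Z_{\le i-1}$. The projection $P_k$ annihilates such a term unless $l\ge k-C$. By \eqref{Zj}, its size is
\[
2^{-(i-k)_+-(j-k)_+-(l-k)_+}W_iW_jW_l,
\]
which is allowed in $\CC_k$. For the remainder we use
\[
|Z|^{N+5}\les|Z_{>k}||Z|^2+|Z_{\le k}|^{N+5}.
\]
The first term is bounded as before. Since $\sum_{j\le l}|Z_j|\les2^{l-k}$ for $l\le k$, the second one contributes
\begin{equation}\label{rem}
\sum_{i\le j\le l\le k}2^{(N+2)(l-k)}W_iW_jW_l .
\end{equation}

The determinant is a polynomial in $Z$. Its terms of order at least three are sums of products $Z_{j_1}Z_{j_2}\p_tF_{j_3}$ with $j_1\le j_2$, multiplied by partial sums up to $j_1$. These are annihilated unless $\max(j_2,j_3)\ge k-C$ and $j_3\le\max(j_2,k)+C$. Let $i\le j\le l$ be the three indices in increasing order. The coefficient of $W_iW_jW_l$ is then
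\[
2^{-(j_1-k)_+-(j_2-k)_+}\les2^{-(i-k)_+}\ga_{l-k},
\]
which is also allowed.

\emph{Step 3. Quadratic terms.} These are bilinear forms in $(Z,\p_tF)$ and in $(Z,Z)$, with coefficients independent of $y$. They vanish when both arguments are normal to $E^\flat$. For the determinant, three columns then lie in the complexified normal plane. For the other term, the differential of $g$ is $E^{\flat T}Z+Z^TE^\flat$. Hence we may assume that one of the two arguments is multiplied by $E^{\flat T}$.

Consider dyadic pieces with indices $j,j'$, where $E^{\flat T}$ acts on the piece with index $j$. Put $l=\max(j,j')$. We need only consider $l\ge k-C$, with $|j-j'|\le C$ if $l>k+C$. By \eqref{Zj} alone, the term has size $2^k\ga_{l-k}W_jW_{j'}$. We claim that $E^{\flat T}$ improves the factor $W_j$ to
\begin{equation}\label{gain}
\tilde W_j\sum_{i\le j}2^{-\max(i,k)}W_i\quad\text{if }j>k,\qquad\quad \tilde W_j\sum_{i\le k}2^{-\max(i,j)}W_i\quad\text{if }j\le k .
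\end{equation}
For $j>k$, write $E^\flat=E_{\le j}(y)-Z_{\le j}$ and use \eqref{tan} and \eqref{Zj}. For $j\le k$, the piece is either $\p_tF_j(z)$ with $z=y$, or an average of $(y-x)\cdot\p E_j(z)$ over $z\in[x,y]$. We then use \eqref{tan} and
\[
E^\flat=E_{\le j}(z)+\sum_{j<i\le k}E_i(z)+\big(E_{\le k}(x)-E_{\le k}(z)\big).
\]
This proves the claim. The resulting coefficients are $2^{-(i-k)_+}\ga_{l-k}$ and $2^{k-\max(i,j)}\ga_{l-k}$ respectively. Both are allowed, since $\max(i,j)$ is at least the middle one of $i,j,j'$. Thus \eqref{key} holds.

\emph{Step 4. The equation for $u_k$.} We have
\[
\LL(m\cdot F_k)=m\cdot\LL F_k+2G^{\al\be}\p_\al m\cdot\p_\be F_k+\LL m\cdot F_k .
\]
By \eqref{frame}, each of $2^k\p m$, $\p^2m$, $\p_tm$ has the form $O(2^kX_k)+E_{\le k}\,O(2^kW_{\le k})$. By \eqref{tan}, the last two terms above, multiplied by $4^k$, are therefore $O(2^kX_k\tilde W_k)$. By \eqref{dG} and \eqref{slow}, the same bound holds for the commutator term $4^k(G\tilde P_k-\tilde P_kG)\p^2(m\cdot F_k)$, and for $(2^k|\p G|+|\p_tG|)u_k^*$. Since $2^kX_k\tilde W_k\les\CC_k$, we obtain \eqref{N-bd}.

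\emph{Step 5. Recovering $F_k$ and $\p_tF_k$.} Every real vector satisfies
\[
v=\Re\big((m\cdot v)\bar m\big)+E_{\le k}GE_{\le k}^Tv .
\]
Since $|\p m|\les\ep2^k$, commuting $m$ with $\tilde P_k$ gives $4^km\cdot F_k=u_k+O(\ep U_k)$. Using \eqref{tan} and \eqref{key} we deduce that
\[
U_k\les u_k^*+\ep\tilde U_k,\qquad(\p_tF_k)^*\les U_k+\ep\tilde W_k+4^{-k}\CC_k .
\]
It remains to show that $4^{-k}\CC_k\les\ep^2(\MM W)_k$. In the terms with $j\le k$ we bound $W_i$ and $W_j$ in $L^\infty$, and use $\sum_{i\le j\le k}2^{i-k}\les1$. In the terms with $j>k$ we bound $W_i$ in $L^\infty$, so that the sum in $i$ gives $\ep2^k(j-k)$. We then use
\[
\phi_k*(W_jW_l)\les2^{kd/2}\|W_j\|_{L^2}(\phi_k*W_l^2)^{1/2}\les\ep2^k2^{(k-j)s_c}(\phi_k*W_l^2)^{1/2}.
\]
The sum in $j$ converges because $s_c>0$. This proves \eqref{W-bd}.
\end{proof}

We regard $\de u_k$ as a wave with the matrix $G$ of the first solution.

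\begin{prop}[The difference equation]\label{cubic-d}
We have $(\de u_k)^*\les U_k^\de+e_kU_k$, and
\begin{gather}
\NN(\de u_k)\les\CC_k(Y,W,W)+\CC_k(W,Y,W)+\CC_k(W,W,Y)+4^k|\de G|U_k,\label{N-d}\\
U_k^\de\les(\de u_k)^*+e_k\tilde U_k+\ep\tilde U_k^\de,\qquad W_k^\de\les(\de u_k)^*+\big(\MM(eW)\big)_k+\ep(\MM W^\de)_k .\label{W-d}
\end{gather}
\end{prop}

\begin{proof}
The first bound follows from \eqref{dm}. Next, $\LL\de u_k=\de(\LL u_k)-\de G^{\al\be}\p_\al\p_\be u_k'$, which accounts for the last term in \eqref{N-d}.

To estimate $\de(\LL u_k)$ we subtract the identities used in the previous proof. Apart from the Taylor remainder, each term there is a product of three factors linear in $F$, which were estimated by $W_i,W_j,W_l$ with $l\ge k-C$, and of bounded factors. The bounded factors are of three kinds:
\begin{itemize}
\item smooth functions of $E^\tau$ and $m^\tau$, with $\tau\le k$;
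\item normalized derivatives such as $2^{-k}\p E_{\le k}$, $2^{-k}A_\al$ and $2^{-k|a|}\p^am$;
\item partial sums $Z_{\le n}$ with $n\le l$.
\end{itemize}
By \eqref{dFt} and \eqref{dm}, their differences are all $O(e_l)$. So either one majorant is replaced by $W^\de$, or $W_l$ is replaced by $e_lW_l$.

The difference of the Taylor remainders is $O(|\de Z|\zeta^{N+4}+e_k\zeta^{N+5})$, where $\zeta=|Z|+|Z'|$. We split it into high and low frequencies as in Step 2. The two spare powers of $2^{l-k}$ in \eqref{rem} convert $e_k$ into $e_l$. The remaining part of $\NN(\de u_k)$ is $O(2^kX_kY_k)$, by \eqref{dG}. This proves \eqref{N-d}.

For \eqref{W-d} we subtract the identities of Step 5. When $Y$ occupies one of the two lower positions of $\CC_k$, we estimate it by \eqref{dFt} in place of \eqref{Ft}. This replaces one factor $\ep$ by at most $e_l$. Hence $4^{-k}$ times the three cubic terms in \eqref{N-d} is $O(\ep(\MM Y)_k)$, which suffices.
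\end{proof}

\section{Bilinear estimates}\label{s:bil}

\begin{prop}\label{bil}
Let $d\ge3$. Let $u,v$ be waves at frequencies $2^k\le2^l$, with possibly different matrices $G,G'$. Then
\[
[u,v]\les2^{\frac{(d-1)k-l}2}\|u\|_{S_k}\|v\|_{S_l}.
\]
\end{prop}

\begin{proof}
Normalize $\|u\|_{S_k}=\|v\|_{S_l}=1$. Put $u^\al=G^{\al\be}\p_\be u$ and
\[
M=|u|^2,\qquad p^\al=2\Im(\bar uu^\al),\qquad T^{\al\be}=4\Re(u^\al\bar u^\be)-G^{\al\mu}G^{\be\nu}\p_\mu\p_\nu M .
\]
The mass and momentum identities are
\[
\p_tM+\p_\al p^\al=R,\qquad\p_tp^\al+\p_\be T^{\al\be}=R^\al+\p_\be R^{\al\be}.
\]
Here $R^{\al\be}=-2G^{\al\be}\Re(\bar u\LL u)$, and each term of $R$ and $R^\al$ contains either $\LL u$ or a first derivative of $G$. By \eqref{slow},
\[
|R|+2^{-k}|R^\al|+|R^{\al\be}|\les\NN(u)u^* .
\]
Primed quantities will refer to $v$ and are evaluated at $y$. Unprimed ones are evaluated at $x$.

Let $a$ be the convolution of $|x|$ with a Gaussian of mass one and width $2^{-k}$. It is convex, $|\p^na|\les2^{k(n-1)}$ for $n\ge1$, and $\p^2a\gtrsim2^kI_d$ for $|x|\le2^{-k}$. Subscripts on $a$ denote derivatives, evaluated at $x-y$. The functional
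\[
\mathcal I(t)=\iint a_\al\,(p^\al M'-Mp'^\al)\,dx\,dy
\]
is $O(2^l)$, and so is the total contribution of the $R$ terms to its variation. Hence
\[
\iiint a_{\al\be}\big(T^{\al\be}M'+MT'^{\al\be}-2p^\al p'^\be\big)\,dx\,dy\,dt=O(2^l).
\]
With $Q^\al=u^\al(x)v(y)-u(x)v^\al(y)$, the symmetric part of the bracket is that of
\[
4\Re(Q^\al\bar Q^\be)+2G^{\al\mu}\p_\mu M\,G'^{\be\nu}\p_\nu M'-G^{\al\mu}G^{\be\nu}\p_\mu\p_\nu M\,M'-M\,G'^{\al\mu}G'^{\be\nu}\p_\mu\p_\nu M' .
\]
In the last three terms we integrate by parts to move the derivatives to $a$. The terms containing $\p G$ or $\p G'$ are $O(2^l)$, by the definitions of $S_k$ and $S_l$. We arrive at
\begin{equation}\label{mor}
4\iiint a_{\al\be}\Re(Q^\al\bar Q^\be)-\iiint a_{\al\be\mu\nu}(G+G')^{\al\mu}(G+G')^{\be\nu}MM'=O(2^l).
\end{equation}
The first integral is nonnegative.

Let $\mathcal H=L^2\dot H^{(3-d)/2}$. The function $M$ belongs to this space, since it is integrable and has bounded spectrum. The Fourier transform of $\p^4a$ is $O(|\xi|^{3-d})$. That of $-\Delta^2a$ is positive, and comparable to $|\xi|^{3-d}$ on the spectrum of $M$. By \eqref{G-hyp}, multiplication by $G-I_d$ has small norm on $\mathcal H$. So if we take $v=u$, the second term of \eqref{mor}, including its sign, is $\gtrsim\|M\|_{\mathcal H}^2$. Therefore
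\begin{equation}\label{L4}
\|M\|_{\mathcal H}^2\les2^k,\qquad\|M\|_{L^2L^2}^2\les2^{k(d-2)} .
\end{equation}
The analogous bounds hold for $M'$. By H\"older's inequality this proves the proposition when $l\le k+C$.

Now let $l>k+C$. By \eqref{L4}, the second term of \eqref{mor} is $O(2^{(k+l)/2})$. Hence $\iiint_{|x-y|\le2^{-k}}|Q|^2\les2^{l-k}$, and the same is true after translating $v$ and $G'$. Define
\[
B(f,h)=\sup_z\iiint_{|x-y-z|\le2^{-k}}|f(x)|^2|h(y)|^2\,dx\,dy\,dt .
\]
Then $B^{1/2}$ is a translation invariant seminorm in each argument, so Bernstein's inequalities hold for it. Since $|u||\p v|\les|Q|+|\p u||v|$, we find
\[
4^lB(u,v)\les B(u,\p v)\les2^{l-k}+4^kB(u,v).
\]
As $B(u,v)$ is finite, it is $O(2^{-k-l})$ if $C$ is large. Finally $|u|^2\les\phi_k*|u|^2$ gives $[u,v]^2\les2^{kd}B(u,v)$.
\end{proof}

\section{Well-posedness in the good gauge}\label{s:wp}

Here we prove Theorem~\ref{gauge-thm}. It suffices to consider compact $I_0$. For $I\subset I_0$ put
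\[
\si_k(I)=2^{ks_c}\|u_k\|_{S_k(I)}.
\]

\subsection{The nonlinear estimate}
For $K\in\Z\cup\{\infty\}$, define the symmetric weight
\[
b(j,l)=b(l,j)=2^{\frac j2-\frac{(d-1)l}2}\,2^{(l-K)_+},\qquad j\le l .
\]
A direct computation shows that for $k\le K$ and $i\le j\le l$,
\begin{equation}\label{arith}
4^{ks_c}\,2^{(k-j)_+-(i-k)_+}\ga_{l-k}\,b(i,l)\,b(j,k)\le\theta_l\cdot\begin{cases}2^{(i-j)/2},&j\le k,\\2^{-|i-k|/2},&j>k,\end{cases}
\end{equation}
where $\theta_l=\ga_{l-k}2^{-(d-1)(l-k)/2}2^{(l-K)_+}$. For $l\le k$ we have $\theta_l\le2^{(N-d)(l-k)}$. For $l\ge k$, since $d\ge3$, we have $\theta_l\le2^{k-l}$, and $\theta_l\le4^{k-l}$ if $K=\infty$.

\begin{lemma}\label{nonlin}
Let $c,a$ be frequency envelopes such that $[u_j,u_l]\les b(j,l)c_ja_l$ on $I$, for all $j,l$. Suppose that $\sum_{j\le K}c_j^2+\sup_jc_j^2\les\mu^2$. Then for $k\le K$ and $t_0\in I$,
\[
\si_k(I)^2\les4^{ks_c}\|\p^2F_k(t_0)\|_{L^2}^2+\mu^2a_k^2 .
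\]
\end{lemma}

\begin{proof}
The weight $b(j,l)c_ja_l$ grows by a factor of at most $2^{5/8}$ per step in each index. So \eqref{W-bd} and Lemma~\ref{transfer}, applied in each index in turn, give
\begin{equation}\label{WW}
[W_j,W_l]\les b(j,l)c_ja_l .
\end{equation}
In $\iint\CC_k(W,W,W)u_k^*$ we have $\phi_k*u_k^*\les W_k$. We pair $W_i$ with $W_l$ and $W_j$ with $W_k$. By \eqref{N-bd}, \eqref{arith} and Young's inequality,
\[
4^{ks_c}\iint\NN(u_k)u_k^*\les\mu^2a_k\sum_l\big(1+(l-k)_+\big)\theta_la_l\les\mu^2a_k^2 .
\]
Now apply \eqref{energy}.
\end{proof}

\subsection{Induction on the time scale}
For $L\ge1$ define
\[
\mu(L)^2=\sup\Big\{\sum_{k\le K}\si_k(I)^2:\ K\in\Z,\ I\subset I_0,\ |I|\le L4^{-K}\Big\}.
\]
By \eqref{crude} and \eqref{Ft}, for $t_0\in I$,
\[
\sum_{k\le K}\si_k(I)^2\les\|\p^2F(t_0)\|_{\dot H^{s_c}}^2+4^K\|(\p^2F,\p_tF)\|_{L^2(I;\dot H^{s_c})}^2 .
\]
Hence $\mu(1)\les\ep$. Halving the intervals gives $\mu(2L)\le\sqrt2\,\mu(L)$. We claim that, uniformly in $L$,
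\begin{equation}\label{boot}
\mu(L)^2\les\ep^2+\mu(L)^4 .
\end{equation}

Fix $K$ and $I$ as in the supremum. Let $\hat\si_j=\si_j(I)$ for $j\le K$, and $\hat\si_j=\mu(L)$ for $j>K$. If $l>K$, divide $I$ into $4^{l-K}$ equal intervals $I'$. On each of them $\si_j(I')\le\hat\si_j$ for all $j\le l$. We apply Proposition~\ref{bil} on each $I'$ and sum the squares. If $l\le K$, we apply it on $I$. In both cases we obtain, on $I$,
\[
[u_j,u_l]\les b(j,l)\,\hat\si_j\hat\si_l,\qquad j\le l .
\]
The envelope $c_k=\sup_j2^{-|j-k|/8}\hat\si_j$ satisfies $c_k\le\mu(L)$ and $\sum_{k\le K}c_k^2\les\mu(L)^2$. Lemma~\ref{nonlin} with $a=c$, summed over $k\le K$, now gives \eqref{boot}.

For small $\ep$, induction on $n$ yields $\mu(2^n)\le C\ep$ with $C$ independent of $n$. Therefore $\si_k:=\si_k(I_0)$ satisfies
\begin{equation}\label{global}
\sum_{k\in\Z}\si_k^2\les\ep^2 .
\end{equation}
From now on $I=I_0$, $K=\infty$ and $c_k=\sup_j2^{-|j-k|/8}\si_j$, so that $\sum_kc_k^2\les\ep^2$.

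\subsection{Frequency envelope bounds}
Let $a$ and $a^0$ be the envelopes \eqref{env} of $\si_k$ and of $2^{ks_c}\|\p^2F_k(0)\|_{L^2}$. Proposition~\ref{bil} and Lemma~\ref{nonlin} give $\si_k\les a_k^0+\ep a_k$. By the minimality of $a$, it follows that $a\les a^0$. From \eqref{W-bd}, Lemma~\ref{transfer} and \eqref{WW} we conclude that
\begin{equation}\label{env-bd}
\|W_k\|_{L^\infty L^2}+2^{-ks_c/2}\|W_k\|_{L^4L^4}\les2^{-ks_c}a_k^0 .
\end{equation}
Since $0\le\si-s_c<r$, this implies part a) of Theorem~\ref{gauge-thm}.

\subsection{Uniqueness and weak Lipschitz dependence}
Both $F$ and $F'$ satisfy \eqref{global}, and we let $c$ be the sum of their envelopes. We take
\[
D=\|\de F\|_{L^\infty\dot B^{(d-1)/2}_{2,\infty}}+D_1,\qquad D_1=\sup_k2^{k(s_c-\frac32)}\|\de u_k\|_{S_k}.
\]
This number is finite. Indeed, by \eqref{crude},
\[
\|\de u_k\|_{S_k}\les\|\de u_k(0)\|_{L^2}+2^k|I_0|^{1/2}\|W_k\|_{L^\infty L^2}.
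\]
By \eqref{dm}, used at time $0$ only, the first term contributes $O(D_0)$ to $D_1$, where $D_0=\|\de F(0)\|_{\dot B^{(d-1)/2}_{2,\infty}}$. The contribution of the second is finite, because $\p^2F,\p_tF\in L^\infty H^{s_c}$ and $s_c\ge\frac12$.

Put $e_{j,l}=2^{-(l-j)_+/8}e_{\max(j,l)}$, so that $e_j\le e_{j,l}$. Let $v$ be one of $u_l,u_l',\de u_l$, and let $\nu=2^{ls_c}\|v\|_{S_l}$. Proposition~\ref{bil}, the pointwise bounds \eqref{W-bd} and \eqref{W-d}, and Lemma~\ref{transfer} give in turn
\[
[W_j,v]\les b(j,l)c_j\nu,\qquad[U_j^\de,v]\les b(j,l)e_j\nu,\qquad[Y_j,v]\les b(j,l)e_{j,l}\nu .
\]
One more application of Lemma~\ref{transfer}, now in the index $l$, gives
\[
[Y_j,W_l]\les b(j,l)e_{j,l}c_l .
\]
Here we used that $b(j,l)e_{j,l}c_l$ grows by a factor of at most $2^{5/8}$ per step in each index.

We multiply \eqref{N-d} by $4^{ks_c}(\de u_k)^*$ and integrate, pairing the factors as in Lemma~\ref{nonlin}. The three cubic terms are bounded by the sum over $i\le j\le l$ of the right side of \eqref{arith}, multiplied by
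\[
e_k\big(\ep^2e_{i,l}+\ep^2e_{j,k}+c_ic_je_l\big).
\]
After summing in $i$ and $j$, we are left with
\[
\ep^2e_k\sum_l\big(1+(l-k)_+\big)\theta_l\,e_{\max(k,l)}\les\ep^2e_k^2,
\]
because $\theta_l\le4^{k-l}$ for $l\ge k$. In the last term of \eqref{N-d} we use \eqref{deG}, and pair $U^\de$ with $\de u_k$. Its contribution is
\[
\les\ep^2e_k\sum_{i\le j\le k}4^{k-j}2^{\frac{i+j}2-k}e_j\les\ep^2e_k\sum_{j\le k}2^{k-j}e_j\les\ep^2e_k^2 .
\]
By \eqref{energy} we obtain $D_1\les D_0+\ep D$. The first bound in \eqref{W-d} gives $D\les D_1+\ep D$. Hence $D\les D_0$, which is part b).

\subsection{Continuous dependence}
In the setting of part c), part b) shows that $P_{\le k}(F^n-F)\to0$ in $L^\infty\dot H^{s+2}$ for each $k$. The envelopes of the data converge in $\ell^2$ with weight $2^{k(s-s_c)}$. So by \eqref{env-bd}, the remaining high frequency parts tend to zero as $k\to\infty$, uniformly in $n$. This completes the proof of Theorem~\ref{gauge-thm}.

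\section{The construction of the gauge and of the flow}\label{s:flow}

\subsection{Changes of parametrization}

\begin{lemma}\label{change}
Let $\Phi$ be bi-Lipschitz. Suppose that $F$ and $\tilde F=F\circ\Phi$ have uniformly elliptic metrics and second derivatives in $H^\si$, where $\si\ge s_c$. Then $\p^2\Phi\in H^\si$. Composition with $\Phi$ and multiplication by $\p\Phi$ are bounded on $H^{\rho}$ for $0\le\rho\le\si+\frac12$. All bounds depend only on those in the hypotheses.

If both maps are $\frac12$-flat, then these operators are uniformly bounded on $\dot H^\rho$ for $0\le\rho\le s_c$, and
\[
\|\p^2\Phi\|_{\dot H^{s_c}}\les\|\p^2F\|_{\dot H^{s_c}}+\|\p^2\tilde F\|_{\dot H^{s_c}}.
\]
\end{lemma}

\begin{proof}
The identity $\tilde g=\p\Phi^T(g\circ\Phi)\p\Phi$ controls the bi-Lipschitz constant. We also have $\p\Phi=(q\circ\Phi)\tilde E$, where $q=g^{-1}E^T$. For integers $0\le n<d/2$, the derivatives of order $n$ of $q$ and $\tilde E$ lie in $L^{d/n}$. By the chain rule, H\"older's inequality and induction on $n$, so do those of $\p\Phi$. By Sobolev's inequality, both operators are then bounded on $\dot H^n$. By interpolation they are bounded on $\dot H^\rho$ for $0\le\rho\le s_c$. It follows that $\p(q\circ\Phi)$ and $\p^2\Phi$ lie in $H^{s_c}$, with the stated bound.

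Suppose now that $\p^2\Phi\in H^\rho$ with $\rho\ge s_c$. Then $\p\Phi$ multiplies $H^{\rho+1/2}$, and by the chain rule composition is bounded on this space too. So $\rho$ can be raised in steps of at most $\frac12$ until it reaches $\si$.
\end{proof}

Composition with such a fixed $\Phi$ also preserves the property $\p^2F\in C(I;H^\si)$. The only term which needs comment is $(E(t)\circ\Phi)\p^2\Phi$. For it, approximate $\p^2\Phi$ by test functions, and use that multiplication by $E(t)\circ\Phi$ is locally uniformly bounded on $H^\si$.

\subsection{Proof of Proposition \ref{gauge-prop}}
After a linear change of variables we have $E_\infty^TE_\infty=I_d$. At each time this changes the flatness by at most a constant factor.

\emph{Step 1. A continuity argument at fixed time.} Let $F^\tau\in E_\infty x+H^\infty$ be a smooth path of $\ep$-flat maps, starting at the linear map $E_\infty x$. Let $p=r+2$. We construct $\Phi^\tau\in x+H^p$, starting at the identity, such that $\tilde F=F^\tau\circ\Phi^\tau$ satisfies $\GG(\tilde F)=0$. For this we solve
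\begin{equation}\label{gauge-ode}
\GG'(\tilde F)\big[(\p F^\tau\circ\Phi)\,\p_\tau\Phi+(\p_\tau F^\tau)\circ\Phi\big]=0 .
\end{equation}
We work in the open set where $\tilde F$ has flatness less than a fixed small constant $\ep_*\gg\ep$. There $\p\Phi$ is nearly orthogonal, so $\Phi$ is an orientation preserving bi-Lipschitz diffeomorphism.

By Lemma~\ref{lin}, the operator $\eta\mapsto\GG'(\tilde F)[(\p F^\tau\circ\Phi)\eta]$ is an $O(\ep_*)$ perturbation on $L^2$ of multiplication by $\p\Phi^T(g^\tau\circ\Phi)$. So it is invertible on $L^2$. It is also invertible on $H^p$. Indeed, suppose that $v=(\p F^\tau\circ\Phi)\eta\in H^\rho$ and $\GG'(\tilde F)v\in H^p$. Since also $\tilde\Pi v=0$, with $\p\tilde\Pi=\p(\Pi^\tau\circ\Phi)\in H^{p-1}$, both paraproducts
\[
\sum_l\tilde E_{\le l-3}^Tv_l,\qquad\sum_l\tilde\Pi_{\le l-3}v_l
\]
lie in $H^{\min(\rho+1,p)}$. The matrix $(\tilde E^T,\tilde\Pi)$ has a Lipschitz left inverse, so $v$ lies in the same space, and we iterate. The resulting bound for the inverse depends only on the path and on $\|\Phi-x\|_{H^p}$.

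Thus \eqref{gauge-ode} is a smooth ordinary differential equation in $H^p$, and it preserves $\GG(\tilde F)=0$. To continue its solution we use the Gauss formula, in the schematic form
\[
\p\tilde E=\tilde E\,\tilde g^{-1}\p\tilde g-\p(\Pi^\tau\circ\Phi)\,\tilde E .
\]
We apply \eqref{g-est} and the Leibniz rule $\|fq\|_{\dot H^\si}\les\|f\|_{\dot H^\si}\|q\|_{L^\infty}+\|f\|_{L^d}\|\p q\|_{\dot H^\si}$. After absorbing the terms $O(\ep_*\|\p\tilde E\|_{\dot H^\si})$, we get
\begin{equation}\label{apriori}
\|\p^2\tilde F\|_{\dot H^\si}\les\|\p(\Pi^\tau\circ\Phi)\|_{\dot H^\si},\qquad0\le\si\le r .
\end{equation}
For $\si\le s_c$, Lemma~\ref{change} bounds the right side by $\|\p^2F^\tau\|_{\dot H^\si}$. With \eqref{g-est}, this shows that $\tilde F$ is $C\ep$-flat. Alternating \eqref{apriori} and Lemma~\ref{change} in steps of at most $\frac12$, we bound $\p^2\tilde F$ and $\p^2\Phi$ in $H^\si$ in terms of $\|\p^2F^\tau\|_{H^\si}$, for $s_c\le\si\le r$. Finally $\|\p_\tau\Phi\|_{L^2}\les\|\p_\tau F^\tau\|_{L^2}$. So the solution exists along the whole path.

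\emph{Step 2. Approximation.} Work on a compact time interval, and let $n$ be large. For each $t$, apply Step 1 to the path
\[
E_\infty x+P_{\le\tau}(1-P_{\le-n})F(t),\qquad-n-1\le\tau\le n .
\]
By \eqref{low}, these maps are $C\ep$-flat for large $n$ if $F(t)$ is $\ep$-flat. Call the endpoint $F^n(t)$, and the resulting maps $\Phi^n(t)$ and $\tilde F^n(t)$. They are Lipschitz in $t$. Differentiating $\GG(\tilde F^n)=0$ in time and using the invertibility on $L^2$, we get
\[
\|\p_t\Phi^n\|_{L^2}+\|\p_t\tilde F^n\|_{L^2}\les\|\p_tF\|_{L^2}.
\]
After time independent translations we may assume that $F^n(0,0)=F(0,0)$ and $\Phi^n(0,0)=0$. Then $F^n\to F$ locally uniformly. Along a subsequence, $\Phi^n\to\Phi$ and $\tilde F^n\to\tilde F:=F\circ\Phi$ locally uniformly. Moreover $\tilde E^n\to\tilde E$ boundedly and in $L^2_{loc}$. The gauge condition and the bounds a), b) pass to the limit.

The defect $\Pi\p_tF-J\bH$ of $F^n$ tends to zero in $L^2L^2$. That of $\tilde F^n$ is its composition with $\Phi^n$, so it also tends to zero. The defect is linear in $(\p_tF,\p^2F)$, with coefficients continuous in $E$. Hence $\tilde F$ solves \eqref{smcf}.

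A diagonal subsequence handles noncompact intervals. Since $\tilde F^n(0)$ depends only on $F(0)$, we obtain c) by using one subsequence for both solutions. \qed

\subsection{Proof of Theorem \ref{main}}
Choose $\ep_1$ so that Proposition~\ref{gauge-prop} applies, and so that Theorem~\ref{gauge-thm} applies to $C\ep_1$-flat solutions. Then choose $\ep_0\ll\ep_1$.

\emph{Step 1. Uniqueness of small solutions.} Suppose that two $\ep_1$-flat weak solutions agree at some time. By Proposition~\ref{gauge-prop}c) and Theorem~\ref{gauge-thm}b), their gauged versions coincide. So the two solutions are reparametrizations of each other at all times.

\emph{Step 2. Regularity of small solutions.} Let $F$ be an $\ep_1$-flat weak solution. Suppose that $F(0)$ is $\ep$-flat and that $\p^2F(0)\in H^\si$, where $s_c\le\si\le r$. By Theorem~\ref{gauge-thm}a) and \eqref{g-est}, the gauged solution $\tilde F$ is $C\ep$-flat, and $\p^2\tilde F$ is bounded and continuous in $\dot H^{s_c}\cap\dot H^\si$. By \eqref{Ft},
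\[
\|\p_tP_{\le0}\p^2\tilde F\|_{L^2}\les\|\p^2\tilde F\|_{L^2}\les\|P_{\le0}\p^2\tilde F\|_{L^2}+\ep .
\]
So $\p^2\tilde F$ is continuous in $H^\si$, and grows at most exponentially. By \eqref{g-form}, $\tilde g$ is continuous in $L^\infty$.

Write $\tilde F(0)=F(0)\circ\Phi_0$ and put $\hat F(t)=\tilde F(t)\circ\Phi_0^{-1}$. By Lemma~\ref{change}, this is a $C\ep$-flat weak solution with $\hat F(0)=F(0)$, $\p^2\hat F\in CH^\si$ and $\hat g\in CL^\infty$. It satisfies
\begin{equation}\label{growth}
\|\p^2\hat F(t)\|_{H^\si}+\|\p_t\hat F(t)\|_{L^2}\le C\big(|t|,\|\p^2F(0)\|_{H^\si}\big).
\end{equation}

\emph{Step 3. Existence.} We use the following case of the local theorem of Huang--Tataru \cite[Theorem 1.2]{HT3}, which holds for integers $r>\frac d2+5$. Let $F_0$ parametrize a smooth immersed submanifold, with $\frac12I_d\le g_0\le2I_d$ and $\|\p^2F_0\|_{H^r}\le M$. Then there is a smooth solution on an interval $[0,T(M)]$, whose second fundamental form is bounded by $C(M)$ in the intrinsic $H^r$ norm.

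Parametrize this solution so that $\p_tF=J\bH$. Then $\p_tg$ is quadratic in the second fundamental form. Since $r\ge2d+6$, Gronwall's inequality gives $\|\p_tF\|_{H^d}\le C(M)$. Thus the flatness increases by at most $C(M)t$.

Start from $F_0^n=P_{\le n}F_0$, which is $C\ep$-flat by \eqref{low} and has $\p^2F_0^n\in H^\infty$. We alternate the local theorem with Step 2, applied with $\si=r$ on the whole interval reached so far. Each time, Step 2 restores the same $O(\ep)$ flatness. By \eqref{growth}, the time steps are bounded below on bounded intervals. Negative times follow by reflection. We obtain global $C\ep$-flat solutions $F^n$, which satisfy \eqref{growth} with $\si=s_c$ uniformly in $n$.

As in the proof of Proposition~\ref{gauge-prop}, a subsequence converges to a $C\ep$-flat weak solution with data $F_0$. Step 2 with $\si=s$ now gives part a). Step 1 gives part b) under the first assumption.

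\emph{Step 4. Uniqueness without smallness.} Let $F'$ satisfy \eqref{cont}. Let $I'$ be the set of $t\in I$ for which $F'(t)$ is a reparametrization $F(t)\circ\Phi_t$ of $F(t)$. It contains $0$.

The set $I'$ is closed. Indeed, on a compact time interval the maps $\Phi_t$ are uniformly bi-Lipschitz, by the ellipticity of $g$ and $g'$. Since $E-E_\infty$ is bounded in $L^{2d}$, Morrey's inequality gives $F(t,x)=E_\infty x+O(\langle x\rangle^{1/2})$. So $\Phi_t(0)$ is bounded, and the Arzel\`a--Ascoli theorem applies.

The set $I'$ is also open. If $t_0\in I'$, then by Lemma~\ref{change} the family $F'(t)\circ\Phi_{t_0}^{-1}$ is a weak solution satisfying \eqref{cont}. At time $t_0$ it equals $F(t_0)$, which is $C\ep_0$-flat. It is therefore $\ep_1$-flat near $t_0$, and Step 1 applies.

Hence $I'=I$, and the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \emph{Paracomposition et op\'erateurs paradiff\'erentiels}, Comm. Partial Differential Equations 11 (1986), 87--121.

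\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.

\bibitem{CSZ} X. Chen, S. Shen and Z. Zhang, \emph{The unconditional uniqueness for the energy-supercritical NLS}, arXiv:2104.06592.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem{HLT} J. Huang, Z. Li and D. Tataru, \emph{Global regularity of skew mean curvature flow for small data in $d\ge4$ dimensions}, arXiv:2209.08941.

\bibitem{HT1} J. Huang and D. Tataru, \emph{Local well-posedness of skew mean curvature flow for small data in $d\ge4$ dimensions}, arXiv:2101.00358.

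\bibitem{HT2} J. Huang and D. Tataru, \emph{Local well-posedness of the skew mean curvature flow for small data in $d\ge2$ dimensions}, arXiv:2202.10632.

\bibitem{HT3} J. Huang and D. Tataru, \emph{Local well-posedness of the skew mean curvature flow for large data}, arXiv:2512.21634.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.

\bibitem{Ka} T. Kato, \emph{On nonlinear Schr\"odinger equations. II. $H^s$-solutions and unconditional well-posedness}, J. Anal. Math. 67 (1995), 281--306.

\bibitem{Kh} B. Khesin, \emph{Symplectic structures and dynamics on vortex membranes}, Mosc. Math. J. 12 (2012), 413--434.

\bibitem{KT} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003), 1449--1464.

\bibitem{LSZZ} N.-A. Lai, J. Shao, Z. Zhang and Y. Zhou, \emph{Global well-posedness in the critical Besov space of the skew mean curvature flow in $\R^d$: $d\ge5$}, arXiv:2505.03609.

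\bibitem{Li} Z. Li, \emph{Global and local theory of skew mean curvature flows}, arXiv:2010.14011.

\bibitem{LZ} Y. Luo and J. Zheng, \emph{Unconditional uniqueness for the cubic nonlinear Schr\"odinger equation in $\dot H^{1/2}(\R^3)$}, arXiv:2610.06501.

\bibitem{MP} N. Masmoudi and F. Planchon, \emph{Unconditional well-posedness for wave maps}, arXiv:1111.4374.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

\bibitem{SZZ1} J. Shao, Z. Zhang and Y. Zhou, \emph{Global well-posedness in the critical Besov space of the skew mean curvature flow in $\R^d$: $d\ge3$}, arXiv:2611.39286.

\bibitem{SZZ2} J. Shao, Z. Zhang and Y. Zhou, \emph{A sharp regularity threshold for the skew mean curvature flow of surfaces near a plane}, arXiv:2612.50586.

\bibitem{So} C. Song, \emph{Local existence and uniqueness of skew mean curvature flow}, arXiv:1904.03822.

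\bibitem{SS} C. Song and J. Sun, \emph{Skew mean curvature flow}, arXiv:1502.04525.

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps. I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001), 299--328.

\end{thebibliography}

\end{document}
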